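# Abelian counterexamples to the Goemans–Linial conjecture, and the sharp integrality gap on abelian Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Austin, Naor and Valette conjectured that every invariant metric of negative type on an abelian group embeds into $L_1$ with bounded distortion. We disprove this, already for cyclic groups. We also show that the worst integrality gap of the Goemans–Linial relaxation of uniform sparsest cut, over abelian Cayley graphs with at most $n$ vertices, is $\Theta(\log\log n)$. The previous bounds were $16/15$ and $O(\sqrt{\log n})$. The upper bound comes from rounding a single character. The same method gives a constant-factor approximation in subexponential time.

## 1. Introduction

A pseudometric $\delta$ has *negative type* if $\delta(x,y)=\|F(x)-F(y)\|^2$ for some map $F$ into a Hilbert space. On an abelian group it is *invariant* if it depends only on $x-y$.

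Let $G$ be an abelian group of order $n\ge2$. A weighted Cayley graph on $G$ is given by a symmetric probability measure $w$ on $G\setminus\{0\}$. We assume that its support $S$ generates $G$, and we call $d=|S|$ the degree. For a nonzero pseudometric $\delta$ on $G$, put
$$\operatorname{val}(\delta)=\frac{\sum_s w_s\,\mathbb E_x\,\delta(x,x+s)}{\mathbb E_{x,y}\,\delta(x,y)} .$$
The *sparsity* $\Phi(Q)$ of a nonempty proper subset $Q$ is the value of $|1_Q(x)-1_Q(y)|$, and $\Phi=\min_Q\Phi(Q)$. The Goemans–Linial relaxation, denoted $\mathrm{SDP}$, is the minimum of $\operatorname{val}$ over pseudometrics of negative type. Thus $\mathrm{SDP}\le\Phi$, and $\Phi/\mathrm{SDP}$ is the *integrality gap*.

### Previous results

**Embeddings.** Goemans and Linial conjectured that metrics of negative type embed into $L_1$ with bounded distortion. Khot and Vishnoi [KV] disproved this, and there are invariant counterexamples on the Heisenberg group [LN, CK, NY].

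For invariant metrics of negative type on a finite abelian group of exponent $m$, Austin, Naor and Valette [ANV, Proposition 3.3] proved that the distortion is $O(\log m)$. They conjectured that the dependence on $m$ can be removed. Naor [N, §4.3.4] asked specifically about cyclic groups. The conjecture is recorded as open in [CNR].

**Sparsest cut.** For every graph the gap is $O(\sqrt{\log n})$ [ARV], and a recent preprint [O] shows that this is nearly sharp. For abelian Cayley graphs, Oveis Gharan and Trevisan [OT] proved the bound $O(\sqrt d)$. The best lower bound I know of for this class is $16/15$, due to Stamoulis [S].

Trevisan asked whether sparsest cut on abelian Cayley graphs has a polynomial-time constant-factor approximation. D'Orsi, Jones, Ruotolo, Vadhan and Zhang [DJRVZ] gave a $(1+\varepsilon)$-approximation in time $n^{O(1)}\exp((d/\varepsilon)^{O(d)})$. They conjectured a positive answer, and noted that a subexponential algorithm for all degrees would already be of interest.

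### New results

Below, $c>0$ is an absolute constant. Algorithms receive $w$ and a presentation of $G$ as a product of cyclic groups.

**Theorem 1.** *The Austin–Naor–Valette conjecture is false.*

1. *For infinitely many $n$, some invariant metric of negative type on $\mathbb Z/n$ has $L_1$-distortion at least $c\log\log n$.*
2. *For every large prime $p$, some invariant metric of negative type on a finite vector space over $\mathbb F_p$ has $L_1$-distortion at least $c\log p$. Hence the bound of [ANV] is sharp.*
3. *Some invariant metric of negative type on $\mathbb Z$ has no bi-Lipschitz embedding into $L_1$.*

**Theorem 2.**

1. *In every weighted abelian Cayley graph one can find, in polynomial time, a set $Q$ with*
$$\Phi(Q)\le 4\pi\ln\bigl(2\min\{d,\,4\log_2 n\}\bigr)\cdot \mathrm{SDP}.$$
*The set $Q$ is the preimage of a half-circle under a character.*
2. *For every large $M$ there is a simple unweighted Cayley graph of a cyclic group of order at most $M$ with $\Phi/\mathrm{SDP}\ge c\max\{\log\log M,\log d\}$.*

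**Theorem 3.** *For every $0<\varepsilon\le1/2$, sparsest cut on weighted abelian Cayley graphs has a randomized $O(\log(1/\varepsilon))$-approximation whose running time is $\exp(O(n^\varepsilon))$ times a polynomial in the input size.*

A polynomial-time constant-factor approximation remains open. Theorem 2 shows that its guarantee cannot be proved by comparison with the Goemans–Linial value.

### Method and notation

The starting point is the idea of Kohayakawa, Rödl and Schacht [KRS]. The eigenvectors of an abelian Cayley graph are characters, which take values on a circle. A single character can therefore be turned into vertex sets with no loss depending on the density. They do this with preimages of arcs, and also by a random rounding due to Gowers.

Section 2 applies this idea to sparse cuts. The analysis loses a constant for each relevant dyadic scale of angles, and only $O(\log\log n)$ scales are relevant. Sections 3 and 4 construct groups in which every cut suffers this loss. Section 5 proves Theorem 3.

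Norms and Fourier coefficients of functions on $G$ use the uniform probability measure, and $|x|$ is the Euclidean norm of a vector. We write $\Delta_sf(x)=f(x+s)-f(x)$ and $e(\theta)=e^{2\pi i\theta}$. If $Q$ has density $\alpha$, then
$$\Phi(Q)=\frac{\sum_s w_s\|\Delta_s1_Q\|_1}{2\alpha(1-\alpha)}.$$

## 2. Rounding one character

For a character $\chi$, write $\chi(s)=e(\theta_\chi(s))$ with $\theta_\chi(s)\in(-\frac12,\frac12]$. Put
$$N(\chi)=\sum_s w_s|\theta_\chi(s)|,\qquad h=\min_{\chi\ne1}N(\chi)>0 .$$

**Lemma 4.** *For $\chi\neq1$, some preimage $Q$ of a half-circle under $\chi$ has $\Phi(Q)\le2\pi N(\chi)$.*

*Proof.* A uniformly random half-circle separates $\chi(x)$ from $\chi(y)$ with probability $2|\theta_\chi(x-y)|$. So the expected numerator of $\Phi(Q)$ is $2N(\chi)$. The expected denominator is
$$2\,\mathbb E_z|\theta_\chi(z)|\ge\tfrac1\pi\,\mathbb E_z(1-\operatorname{Re}\chi(z))=\tfrac1\pi .$$
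Some outcome has ratio at most the ratio of these expectations. ∎

The next lemma averages over the multiples of a generator, in the spirit of [ANV].

**Lemma 5.** *Let $\delta(x,y)=\|F(x)-F(y)\|^2$ be a pseudometric with $\mathbb E_{x,y}\delta(x,y)=1$. Put $\rho(z)=\mathbb E_x\delta(x,x+z)$, and put $\mu(\chi)=2\|\widehat F(\chi)\|^2$ for $\chi\ne1$. Then $\mu$ is a probability measure, and*
$$\mu\{\chi:|\theta_\chi(s)|\ge u\}\le\rho(s)/u\qquad(s\in G,\ u>0).$$

*Proof.* Parseval's identity gives $\rho(z)=\sum_{\chi\ne1}\mu(\chi)(1-\operatorname{Re}\chi(z))$. Averaging over $z$ shows that $\mu$ has mass $1$.

Let $m=\lceil1/u\rceil$. If $|\theta_\chi(s)|\ge u$, then $\bigl|\frac1m\sum_{j=0}^{m-1}\chi(js)\bigr|\le\frac1{2mu}\le\frac12$. The triangle inequality gives $\rho(js)\le j\rho(s)$. Therefore
$$\tfrac12\,\mu\{|\theta_\chi(s)|\ge u\}\le\frac1m\sum_{j=0}^{m-1}\rho(js)\le\frac{m-1}2\rho(s)\le\frac{\rho(s)}{2u}.\qquad∎$$

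For $s\in S$ define
$$\sigma_s=\max_{\chi\ne1}\frac{|\theta_\chi(s)|}{N(\chi)}>0,\qquad \Sigma=\sum_s w_s\sigma_s .$$
Similar importance scores are used in Cayley graph sparsification [HLMPZ, BKLM].

**Lemma 6.** $1\le\Sigma\le\min\{d,4\log_2n\}$.

*Proof.* The lower bound is immediate, and $\Sigma\le d$ because $w_s\sigma_s\le1$.

Let $r=\lfloor\Sigma/2\rfloor+1$. Sample $s_1,\dots,s_r$ independently, choosing $s$ with probability $w_s\sigma_s/\Sigma$. For each $s$ fix a character attaining $\sigma_s$, and let $\chi_i$ be the one fixed for $s_i$. Put
$$M_{ij}=\frac{|\theta_{\chi_i}(s_j)|}{\sigma_{s_j}N(\chi_i)} .$$
Then $M_{ii}=1$, and $\mathbb EM_{ij}=1/\Sigma$ for $i\ne j$. By Markov's inequality, each $i$ satisfies $\sum_{j\ne i}M_{ij}<1$ with probability at least $1/2$. Fix an outcome in which the set $T$ of such indices has size at least $r/2$.

Suppose that $\prod_{i\in U}\chi_i^{\pm1}=1$ for some nonempty $U\subseteq T$ and some choice of signs. Evaluating at $s_j$, for $j\in U$, gives
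$$N(\chi_j)\le\sum_{i\in U\setminus\{j\}}N(\chi_i)M_{ij}.$$
Summing over $j\in U$ contradicts the definition of $T$. So the $2^{|T|}$ subset products of $(\chi_i)_{i\in T}$ are distinct. Hence $r/2\le\log_2n$, and $\Sigma<2r\le4\log_2n$. ∎

**Proof of Theorem 2(1).** Apply Lemma 5 to an optimal solution of the relaxation, normalized to have mean $1$. Then $\sum_sw_s\rho(s)=\mathrm{SDP}$.

Let $X_s(\chi)=|\theta_\chi(s)|/N(\chi)$. We have $\sum_sw_sX_s=1$ and $X_s\le\sigma_s$. Lemma 5 gives $\mu\{X_s\ge u\}\le\rho(s)/(hu)$. Consequently
$$\mathbb E_\mu X_s\le\frac{\sigma_s}{2\Sigma}+\int_{\sigma_s/(2\Sigma)}^{\sigma_s}\frac{\rho(s)}{hu}\,du=\frac{\sigma_s}{2\Sigma}+\frac{\rho(s)}h\ln(2\Sigma).$$
Multiplying by $w_s$ and summing gives
$$h\le2\ln(2\Sigma)\cdot\mathrm{SDP}.\tag{1}$$
Lemmas 4 and 6 now give the stated bound. The algorithm tries every character and each of its $O(n)$ half-circle preimages. It does not solve the relaxation. ∎

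## 3. Two inequalities

The first inequality shows that a cut must pay separately for each scale.

**Lemma 7.** *Let $H_{-1}\supseteq H_0\supseteq\dots\supseteq H_m$ be subgroups of $G$, and let $E_k$ be averaging over cosets of $H_k$. For all $f:G\to[0,1]$ and $s\in G$,*
$$\sum_{k=0}^m2^{-k}\bigl\|(E_k-E_{k-1})\Delta_{2^ks}f\bigr\|_2^2\le4\|\Delta_sf\|_1 .$$

*Proof.* Let $u_k=\max\{\Delta_{2^ks}f,0\}$. Then $0\le u_k\le1$ and
$$u_{k+1}(x)\le u_k(x)+u_k(x+2^ks).$$
Let $\Psi(v)=2v-v^2$ on $[0,1]$, and let $\Psi(v)=1$ for $v>1$. This function is nondecreasing and concave with $\Psi(0)=0$, so it is subadditive. Since $E_k$ preserves order and commutes with translations,
$$\mathbb E\,\Psi(E_ku_{k+1})\le2\,\mathbb E\,\Psi(E_ku_k).$$
The $E_k$ preserve means, and they are orthogonal projections with increasing ranges. Hence
$$\mathbb E\,\Psi(E_ku_k)=\mathbb E\,\Psi(E_{k-1}u_k)-\|(E_k-E_{k-1})u_k\|_2^2 .$$
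So the nonnegative numbers $B_k=2^{-k}\,\mathbb E\,\Psi(E_{k-1}u_k)$ satisfy
$$B_{k+1}\le B_k-2^{-k}\|(E_k-E_{k-1})u_k\|_2^2 .$$
Telescoping gives $\sum_k2^{-k}\|(E_k-E_{k-1})u_k\|_2^2\le B_0\le2\,\mathbb Eu_0$.

The same argument for $1-f$ handles the negative parts of $\Delta_{2^ks}f$. Combine the two bounds using $\|a-b\|_2^2\le2\|a\|_2^2+2\|b\|_2^2$. ∎

The second inequality produces a metric from Gaussian kernels at many scales. It is related to Choquet's principle that a submodular homogeneous function is subadditive.

**Lemma 8.** *Let $(\mathcal P_\tau)_{0<\tau\le T}$ be partitions of a finite set $I$ that become coarser as $\tau$ increases. For $x\in\mathbb R^I$, let $x_J$ be its restriction to $J$, and put*
$$P(x)=\int_0^T\sum_{J\in\mathcal P_\tau}\bigl(1-e^{-|x_J|^2/\tau^2}\bigr)\,d\tau .$$
*Then $P(x+y)\le P(x)+P(y)$ for all $x,y\in\mathbb R^I$.*

*Proof.* The function $P$ is continuous, even in each coordinate, and nondecreasing in each $|x_i|$. It therefore suffices to work in the open positive orthant, where $P$ is smooth. Let $J(i,\tau)$ be the part of $\mathcal P_\tau$ containing $i$. Differentiating and substituting $\tau=\lambda u$ gives, for $\lambda>0$,
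$$(\partial_iP)(\lambda a)=\int_0^{T/\lambda}\frac{2a_i}{u^2}\exp\Bigl(-\frac{|a_{J(i,\lambda u)}|^2}{u^2}\Bigr)\,du .$$
The right side is nonincreasing in $a_j$ for $j\ne i$. It is also nonincreasing in $\lambda$, because the partitions become coarser. So the Hessian $H(a)$ satisfies
$$H(a)_{ij}\le0\quad(i\ne j),\qquad (H(a)a)_i\le0 .\tag{2}$$

We claim that
$$\langle y,\nabla P(z)\rangle\le\langle y,\nabla P(y)\rangle\quad\text{whenever }0<y\le z\text{ coordinatewise}.\tag{3}$$
Join $y$ to $z$ by the piecewise linear path $z(\lambda)=\min\{z,\lambda y\}$, $\lambda\ge1$, where the minimum is coordinatewise. Write $H=H(z(\lambda))$. Away from the breakpoints,
$$\frac d{d\lambda}\langle y,\nabla P(z(\lambda))\rangle=\sum_iz_i'(\lambda)\,(Hy)_i .$$
The vector $v=\lambda y-z(\lambda)$ is nonnegative. If $z_i'(\lambda)\ne0$, then $z_i'(\lambda)>0$ and $v_i=0$. For such $i$, (2) gives $\lambda(Hy)_i=(Hz(\lambda))_i+(Hv)_i\le0$. This proves (3).

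Applying (3) to the pair $ty\le x+ty$, we obtain
$$P(x+y)-P(x)=\int_0^1\langle y,\nabla P(x+ty)\rangle\,dt\le\int_0^1\langle y,\nabla P(ty)\rangle\,dt=P(y).\qquad∎$$

## 4. The construction

### 4.1 The group and its generators

Let $K$ be a large integer, and put $b=8^K$ and $D=b2^K=16^K$. For $0\le k\le K$, divide $\{1,\dots,D\}$ into $2^{K-k}$ consecutive intervals of length $b2^k$. These are the *blocks of level $k$*. The blocks form a binary tree with fewer than $2^{K+1}$ nodes. In this section $I$ and $J$ always denote blocks.

For each block $J$ choose a group $A_J=(\mathbb Z/p_J)^{m_J}$, where $p_J\ge b$ is prime and
$$2^{|J|}\le|A_J|\le2^{|J|+b/2}.\tag{4}$$
Specific choices are made in §4.4. Put $G=\bigoplus_JA_J$ and $G_I=\bigoplus_{J\subseteq I}A_J$. Write $g_I$ for the projection of $g\in G$ to $G_I$. If $I$ has level $k$, then (4) gives
$$2^{(k+1)|I|}\le|G_I|\le2^{(k+2)|I|}.\tag{5}$$

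Choose independent uniform elements $a_{J,i}\in A_J$ for all $J$ and all $i\in J$. For $1\le i\le D$, let $s_i\in G$ have $A_J$-component $a_{J,i}$ if $i\in J$, and $0$ otherwise. Define
$$\pi_I:\mathbb Z^I\to G_I,\qquad\pi_I(x)=\sum_{i\in I}x_i(s_i)_I .$$
For $J\subseteq I$, the projection of $\pi_I(x)$ to $G_J$ is $\pi_J(x_J)$. Finally, for a complex number $z$ of modulus $1$, put
$$\omega_k(z)=\sum_{l=0}^k2^{l/2}\bigl|1-z^{2^{k-l}}\bigr|^2 .$$

**Lemma 9.** *There is an absolute constant $\beta>0$ such that, for large $K$, the $a_{J,i}$ can be chosen so that the following hold for every $k$ and every block $I$ of level $k$.*

*(a) Every nonzero $x\in\ker\pi_I$ has $|x|>2^k\sqrt{|I|}/16$.*

*(b) Every character $\chi$ of $G_I$ that is nontrivial on $A_I$ satisfies $\sum_{i\in I}\omega_k\bigl(\chi((s_i)_I)\bigr)\ge|I|/\beta$.*

*Proof.* Fix $I$ of level $k$. We bound the probability that each property fails.

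(a) If $|x|\le2^k\sqrt{|I|}/16$, then every entry of $x$ has absolute value less than $b$. So whenever $x_J\ne0$, the sum $\sum_{i\in J}x_ia_{J,i}$ is uniform in $A_J$. These sums are independent, and hence
$$\Pr[\pi_I(x)=0]\le q_I(x):=\prod_{J\subseteq I,\ x_J\ne0}2^{-|J|}.$$
Put $t=2^k/4$, and note that
$$\sum_{j\in\mathbb Z}e^{-j^2/t^2}\le1+\sqrt\pi\,t\le\tfrac32\,2^k.\tag{6}$$
For a block $J$ of level $l\le k$, let $Z_l=\sum_{0\ne x\in\mathbb Z^J}q_J(x)e^{-|x|^2/t^2}$. By (6), and by splitting $J$ into its two halves,
$$Z_0\le(\tfrac34\,2^k)^b,\qquad Z_l=2^{-b2^l}(2Z_{l-1}+Z_{l-1}^2).$$
Let $U_l=3^{2^l-1}(\frac34\,2^{k-l})^{b2^l}$. For $1\le l\le k$ we have $U_{l-1}\ge1$ and $U_l=3\cdot2^{-b2^l}U_{l-1}^2$. Induction therefore gives $Z_l\le U_l$.

The vectors under consideration have $|x|^2/t^2\le|I|/16$. So (a) fails with probability at most
$$e^{|I|/16}Z_k\le\bigl(e^{1/16}\,3^{1/b}\,\tfrac34\bigr)^{|I|}\le0.9^{|I|}.$$

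(b) Put $\nu(u)=\min\{u^2,\sqrt u\}$. We first check that
$$\omega_k(e(\theta))\ge\nu(2^k|\theta|)\qquad(|\theta|\le\tfrac12).$$
Let $u=2^k|\theta|$, and let $l\ge0$ be least with $2^{-l}u\le1/2$. Then $l\le k$. Recall that $|1-e(v)|\ge4|v|$ for $|v|\le1/2$. If $l=0$, the $l$th term of $\omega_k$ is at least $16u^2$. If $l>0$, then $2^{-l}u>1/4$, so that term is at least $2^{l/2}\ge\sqrt u$.

Choose $\beta$ so that $\int_{\mathbb R}e^{-\beta\nu(|u|)}du\le1/100$. Fix $\chi$, and condition on all $a_{J,i}$ with $J\ne I$. The values $z_i=\chi((s_i)_I)$, $i\in I$, are then independent. Each is uniform on a coset of the $p_I$th roots of unity.

The function $\theta\mapsto e^{-\beta\nu(2^k|\theta|)}$ has total variation at most $2$ on the circle. So its average over such a coset is within $2/p_I$ of its integral. For large $K$ this gives
$$\mathbb E\,e^{-\beta\omega_k(z_i)}\le\frac2{p_I}+\frac{2^{-k}}{100}\le\frac{2^{-k}}{50}.$$
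By Markov's inequality, $\sum_i\omega_k(z_i)<|I|/\beta$ with probability at most $(e2^{-k}/50)^{|I|}$. By (5) and a union bound over $\chi$, property (b) fails with probability at most $(4e/50)^{|I|}\le4^{-|I|}$.

The total failure probability over all blocks is at most $2^{K+1}(0.9^b+4^{-b})<1$. ∎

Fix such a choice. By (a) for the top block, the $2D$ elements $\pm s_i$ are distinct and nonzero. Let $w$ be uniform on them.

### 4.2 Every cut has sparsity $\Omega(2^{-K})$

**Proposition 10.** $\Phi\ge2^{-K}/(28\beta)$. *In particular, the graph is connected.*

*Proof.* For $-1\le k\le K$, let $H_k$ be the sum of the $A_J$ over blocks of level greater than $k$. For $\chi\ne1$, let $\ell(\chi)$ be the largest level of a block $I$ such that $\chi$ is nontrivial on $A_I$. Then $E_k-E_{k-1}$ is the projection onto the characters with $\ell(\chi)=k$.

Let $f=1_Q$, where $Q$ has density $\alpha$. For $0\le l\le K$, Lemma 7 applied to the chain $H_{l-1}\supseteq\dots\supseteq H_K$ gives
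$$\sum_{k=l}^K2^{l-k}\sum_{\ell(\chi)=k}|\widehat f(\chi)|^2\,\bigl|1-\chi(s)^{2^{k-l}}\bigr|^2\le4\|\Delta_sf\|_1 .$$
Multiply by $2^{-l/2}$ and sum over $l$. Since $4\sum_{l\ge0}2^{-l/2}<14$,
$$\sum_{\chi\ne1}|\widehat f(\chi)|^2\,2^{-\ell(\chi)}\omega_{\ell(\chi)}(\chi(s))\le14\|\Delta_sf\|_1 .\tag{7}$$

Suppose $\ell(\chi)=k$, and choose $I$ of level $k$ with $\chi$ nontrivial on $A_I$. For $i\in I$ we have $\chi(s_i)=\chi((s_i)_I)$, because $\chi$ is trivial on all higher levels. Lemma 9(b) gives
$$\frac1D\sum_{i=1}^D2^{-k}\omega_k(\chi(s_i))\ge\frac{2^{-k}|I|}{\beta D}=\frac{2^{-K}}\beta .$$
Averaging (7) over $s=s_1,\dots,s_D$ now yields
$$\frac{2^{-K}}\beta\,\alpha(1-\alpha)\le14\sum_sw_s\|\Delta_sf\|_1.\qquad∎$$

### 4.3 A metric of negative type with value $O(2^{-K}/K)$

**Proposition 11.** *For large $K$ there is an invariant metric $\rho(x-y)$ of negative type on $G$ such that*
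$$\rho(s_i)\le4,\qquad\mathbb E_g\,\rho(g)\ge K2^K/256,\qquad\rho(g)\ge1\ \text{ for }g\ne0 .$$

*Proof.* Let
$$r_I(g)=\min\{|x|:x\in\mathbb Z^I,\ \pi_I(x)=g_I\},$$
with $\min\emptyset=\infty$. Put $\tau_{-1}=0$ and $\tau_k=2^k/64$ for $k\ge 0$. Define
$$R(g)=\sum_{k=0}^K\ \sum_{I\text{ of level }k}\ \int_{\tau_{k-1}}^{\tau_k}\bigl(1-e^{-r_I(g)^2/\tau^2}\bigr)\,d\tau .\tag{8}$$
The total length of all the intervals of integration is
$$W=\sum_{k=0}^K2^{K-k}(\tau_k-\tau_{k-1})=(K+2)2^K/128 .$$
We show that $R$ has the required size, is almost subadditive, and is almost of negative type. We then correct both errors.

*Step 1: size.* We have $r_I(s_i)\le1$ if $i\in I$, and $r_I(s_i)=0$ otherwise. Therefore
$$R(s_i)\le\int_0^\infty(1-e^{-1/\tau^2})\,d\tau=\sqrt\pi .$$
If $I$ has level $k$ and $\tau\le\tau_k$, then (5) and (6) give
$$\mathbb E_g\,e^{-r_I(g)^2/\tau^2}\le\frac1{|G_I|}\sum_{x\in\mathbb Z^I}e^{-|x|^2/\tau^2}\le(3/4)^{|I|}\le\tfrac12 .$$
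Hence $\mathbb ER\ge W/2$.

*Step 2: approximate subadditivity.* Fix $g,g'\in G$ and put $L=\sqrt b/32$. Call $I$ *good* if $r_I(g)\le L$ and $r_I(g')\le L$. Since $r_J\le r_I$ for $J\subseteq I$, every sub-block of a good block is good.

Let $I$ be a maximal good block, of level $k$. Let $x,x'\in\mathbb Z^I$ be shortest preimages of $g_I,g'_I$. For $J\subseteq I$, the vector $x_J$ is a preimage of $g_J$ of length at most $L$. By Lemma 9(a), every other preimage is at distance more than $2L$ from it. The same holds for $x'_J$. Thus
$$r_J(g)=|x_J|,\qquad r_J(g')=|x'_J|,\qquad r_J(g+g')\le|x_J+x'_J| .$$
Apply Lemma 8 with $T=\tau_k$, taking $\mathcal P_\tau$ to be the partition of $I$ into blocks of level $l$ when $\tau_{l-1}<\tau\le\tau_l$. The blocks contained in $I$ contribute $P(x)$ to $R(g)$ and $P(x')$ to $R(g')$. They contribute at most $P(x+x')\le P(x)+P(x')$ to $R(g+g')$.

For a block that is not good, the integrand in (8) for $g+g'$ is at most $1$. The integrand for one of $g,g'$ is at least $1-e^{-L^2/\tau_K^2}$, and $L^2/\tau_K^2=2^{K+2}$. Adding up all blocks,
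$$R(g+g')\le R(g)+R(g')+We^{-2^{K+2}}.\tag{9}$$

*Step 3: positive definite kernels.* We use periodized Gaussians, as in embeddings of flat tori [HR]. Fix $I$ of level $k$ and $0<\tau\le\tau_k$, and write $m=|I|$. The function
$$u(y)=\Bigl(\frac4{\pi\tau^2}\Bigr)^{m/4}e^{-2|y|^2/\tau^2}$$
has norm $1$ in $L_2(\mathbb R^I)$, and $\int u(y)u(y+x)\,dy=e^{-|x|^2/\tau^2}$.

Let $\tilde u$ equal $u$ on the ball $|y|\le\tau\sqrt m$ and $0$ elsewhere. If $\gamma$ is a standard Gaussian vector in $\mathbb R^I$, then
$$\|u-\tilde u\|_{L_2}^2=\Pr[|\gamma|^2>8m]\le e^{-2m}\,\mathbb Ee^{|\gamma|^2/4}=e^{-2m}2^{m/2}\le e^{-m}.$$
The function $\kappa(x)=\int\tilde u(y)\tilde u(y+x)\,dy$ is even and positive definite. It vanishes for $|x|>2\tau\sqrt m$, and by Cauchy–Schwarz it is everywhere within $2e^{-b/2}$ of $e^{-|x|^2/\tau^2}$. Define
$$\varphi_{I,\tau}(g)=\sum_{x\in\mathbb Z^I:\ \pi_I(x)=g_I}\kappa(x).$$

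As a function on $G_I$, this has Fourier coefficients $|G_I|^{-1}\sum_x\kappa(x)\overline{\chi(\pi_I(x))}$. They are nonnegative, because $\kappa$ restricted to $\mathbb Z^I$ is positive definite and finitely supported. So $\varphi_{I,\tau}(0)-\varphi_{I,\tau}(g-g')$ is a nonnegative combination of the functions $|\chi(g)-\chi(g')|^2$. In particular, it is a squared Hilbert distance on $G$.

We have $4\tau\sqrt m\le2^k\sqrt m/16$. By Lemma 9(a), each fibre of $\pi_I$ therefore has at most one point in the ball of radius $2\tau\sqrt m$. So $\varphi_{I,\tau}(g)=\kappa(x)$ for a shortest preimage $x$ of $g_I$, and $\varphi_{I,\tau}(g)=0$ if there is no preimage. In either case,
$$\bigl|\varphi_{I,\tau}(g)-e^{-r_I(g)^2/\tau^2}\bigr|\le2e^{-b/2}.$$
Define $R'$ by replacing each integrand in (8) with $\varphi_{I,\tau}(0)-\varphi_{I,\tau}(g)$. Then $R'(g-g')$ is a squared Hilbert distance, and $|R'-R|\le\eta:=4We^{-b/2}$.

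*Step 4: correction.* For large $K$ we have $3\eta+We^{-2^{K+2}}\le1$. By (9),
$$R'(g+g')\le R'(g)+R'(g')+1 .$$
Put $\rho(g)=R'(g)+1_{\{g\ne0\}}$. If $g$ and $g'$ are both nonzero, then
$$\rho(g+g')\le R'(g)+R'(g')+2=\rho(g)+\rho(g').$$
If either is zero, subadditivity is trivial. So $\rho(x-y)$ is a metric. It has negative type, because the discrete metric is also a squared Hilbert distance. Finally, $R\le\rho\le R+2$, so Step 1 gives the stated bounds. ∎

### 4.4 Proofs of Theorem 1 and Theorem 2(2)

Propositions 10 and 11 give, for an absolute constant $c_0>0$,
$$\frac\Phi{\mathrm{SDP}}\ge\frac\Phi{\operatorname{val}(\rho)}\ge c_0K .\tag{10}$$

Suppose $F:G\to L_1$ satisfies $\rho(x-y)\le\|F(x)-F(y)\|_1\le C\rho(x-y)$. An $L_1$ metric on a finite set is a nonnegative combination of cut pseudometrics, so its value is at least $\Phi$. Its value is also at most $C\operatorname{val}(\rho)$. Hence the $L_1$-distortion of $\rho$ is at least $c_0K$.

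It remains to choose the groups $A_J$.

*Cyclic groups.* By Bertrand's postulate, the interval in (4) contains at least $b/2\ge2^{K+1}$ primes. So we can take $A_J=\mathbb Z/p_J$ with all the $p_J$ distinct. Then $G$ is cyclic, its order is at most $2^{(K+2)16^K}$, and $d=2\cdot16^K$. This proves Theorem 1(1). For Theorem 2(2), take the largest $K$ with $2^{(K+2)16^K}\le M$ and use (10).

*Prime exponent.* Given a large prime $p$, let $K=\lfloor\log_8p\rfloor$. Then $b\le p<8b\le2^{b/2}$. So every $A_J$ can be taken to be a vector space over $\mathbb F_p$ satisfying (4). This proves Theorem 1(2).

*The integers.* Take cyclic examples $(\mathbb Z/n_j,\rho_j)$ with $K$ growing so fast that the $n_j$ are pairwise coprime. Choose $\varepsilon_j>0$ with $\sum_{i>j}\varepsilon_i\max\rho_i\le\varepsilon_j$ for every $j$. Then
$$\rho(z)=\sum_j\varepsilon_j\,\rho_j(z\bmod n_j)$$
defines an invariant metric of negative type on $\mathbb Z$.

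The first $n_j$ multiples of $n_1\cdots n_{j-1}$ map bijectively onto $\mathbb Z/n_j$. Between distinct points of this set, the distance lies between $\varepsilon_j\rho_j$ and $\varepsilon_j(\rho_j+1)\le2\varepsilon_j\rho_j$. So $(\mathbb Z,\rho)$ contains every $(\mathbb Z/n_j,\rho_j)$ with distortion at most $2$. This proves Theorem 1(3). ∎

## 5. A constant factor in subexponential time

We use the following theorem of Basu, Kothari, Meka and Tudose [BKMT]. *For every weighted Cayley graph of an abelian group of order $n$, with Laplacian $L$, one can compute in randomized polynomial time a weighted Cayley graph of the same group with $O(\log n)$ generators whose Laplacian $L'$ satisfies $\frac12L\preceq L'\preceq\frac32L$.*

This preserves all cut values up to a constant factor, so we may assume that $d=O(\log n)$.

We show that either one character gives a good cut, or an optimal cut has most of its Fourier mass on few characters. In the second case we use subspace enumeration and cut improvement, following [DJRVZ, AL].

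**Proof of Theorem 3.** Let $A=\lceil C/\varepsilon^2\rceil$, where $C$ is a large absolute constant. The algorithm returns the best cut found either by Lemma 4 or by the procedure below. If $h\le10^4\,\Phi\ln A$, then Lemma 4 suffices. So assume that $h>10^4\,\Phi\ln A$.

By (1) and Lemma 4, $h/(2\ln(2d))\le\Phi\le2\pi h$. Trying successive powers of two, we may assume that we know a number $\phi\in[\Phi,2\Phi]$.

Let $Q$ be an optimal cut, of density $\alpha\le1/2$. Apply Lemma 5 to its normalized cut pseudometric. Then $\mu(\chi)=|\widehat{1_Q}(\chi)|^2/(\alpha(1-\alpha))$ and $\sum_sw_s\rho(s)=\Phi$. Define $v(\chi)\in\mathbb R^S$ by $v_s(\chi)=d\,w_s\theta_\chi(s)/\phi$. Lemma 5 gives
$$\sum_s\mu\{|v_s|\ge u\}\le d/u .\tag{11}$$
For distinct characters $\chi,\chi'$,
$$\sum_s|v_s(\chi)-v_s(\chi')|\ge\frac{d\,N(\chi\overline{\chi'})}\phi>5000\,d\ln A .\tag{12}$$

*Locating the Fourier mass.* Let $z_s(\chi)$ be $v_s(\chi)$ rounded toward zero to an integer if $|v_s(\chi)|\ge A$, and $0$ otherwise. Put
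$$Y_1(\chi)=\sum_s\min\{|v_s(\chi)|,A\},\qquad Y_2(\chi)=\sum_s|z_s(\chi)|^{1/2}.$$
Integrating (11) gives $\mathbb E_\mu Y_1\le d(1+\ln A)$ and $\mathbb E_\mu Y_2\le2d/\sqrt A$. By Markov's inequality, the set
$$\Lambda=\bigl\{\chi\ne1:\ Y_1(\chi)\le1000\,d(1+\ln A),\ \ Y_2(\chi)\le2000\,d/\sqrt A\bigr\}$$
has $\mu(\Lambda)\ge1-1/500$. This set can be computed without knowing $Q$.

Since $\sum_s|v_s-z_s|\le Y_1$, inequality (12) shows that $\chi\mapsto z(\chi)$ is injective on $\Lambda$. Counting the possible vectors $z$ with weights $\exp(-\sum_s|z_s|^{1/2})$ gives
$$|\Lambda|\le e^{2000d/\sqrt A}\Bigl(1+2\sum_{j\ge A}e^{-\sqrt j}\Bigr)^d\le e^{O(d/\sqrt A)}\le n^\varepsilon,$$
provided $C$ is large enough. The algorithm skips any guess $\phi$ for which $|\Lambda|>n^\varepsilon$.

*Enumeration.* Let $V$ be the real span of the real and imaginary parts of the characters in $\Lambda$. The unit vector $(1_Q-\alpha)/\sqrt{\alpha(1-\alpha)}$ is within $1/20$ of the unit ball of $V$. Enumerate all possible $\alpha$, together with a $1/20$-net of that ball of size $\exp(O(n^\varepsilon))$.

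One candidate yields a function $g$ with $\|g-1_Q\|_2^2\le\alpha/100$. The set $Q'=\{g\ge1/2\}$ then differs from $Q$ on a set of density at most $\alpha/25$. Consequently
$$\operatorname{Cov}(1_Q,1_{Q'})\ge\alpha(1-\alpha)-\alpha/25\ge\alpha(1-\alpha)/2 .$$

*Improvement.* For each nontrivial candidate $Q'$, solve the linear program that minimizes $\mathcal E(f)=\sum_sw_s\|\Delta_sf\|_1$ subject to $\operatorname{Cov}(f,1_{Q'})=1$. For the candidate above, a multiple of $1_Q$ shows that the minimum is at most $4\Phi$.

Both $\mathcal E(f)$ and $\operatorname{Cov}(f,1_{Q'})$ are integrals over $t$ of their values on the indicators of the level sets $\{f>t\}$. So some nontrivial level set $U$ of a minimizer satisfies
$$\mathcal E(1_U)\le4\Phi\operatorname{Cov}(1_U,1_{Q'})\le4\Phi\operatorname{Var}(1_U).$$
Thus $\Phi(U)\le2\Phi$, and the algorithm finds $U$ by trying all level sets. ∎
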